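# The Space Complexity of Turnstile Quantiles and Counting Queries, With and Without Privacy

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the memory needed for approximate quantiles in streams with insertions and deletions. Over a universe of size $U$, an $\varepsilon$-approximate median or rank requires $\Theta(\min\{\varepsilon^{-1}\log^{3/2}U,\ \varepsilon^{-2}\log U\})$ words. The $\log^{3/2}U$ factor of the Dyadic CountSketch is therefore inherent. We also obtain tight bounds for small failure probability, for all quantiles at once, and for orthogonal range counting in every fixed dimension. For an arbitrary family of grouped counting queries, we show that the factorization norm $\gamma_2$ determines the space up to one logarithmic factor. Finally, we give differentially private quantile sketches that match the non-private space lower bound.

## 1. Introduction

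### Model

A stream of unit insertions and deletions defines a frequency vector $x\in\mathbb Z^U$, which stays nonnegative throughout. Write $N=\|x\|_1$, $L=\log_2U$, and $R(t)=\sum_{u\le t}x_u$. Streams have length at most $n$, where $U^3\le n\le U^{O(1)}$. A word has $\Theta(L)$ bits.

An algorithm is an automaton with $2^S$ states and free access to a random string, as with the ideal hash functions of [1]. We assume $U$ is sufficiently large, and $\varepsilon_0$ denotes a sufficiently small constant.

Each of the following tasks must be solved with probability $1-\delta$.

- **Rank:** given $t$, estimate $R(t)$ within $\varepsilon N$.
- **Quantile:** given $\phi$, output $y$ with $R(y-1)-\varepsilon N\le\phi N\le R(y)+\varepsilon N$.
- **All ranks:** estimate every $R(t)$ within $\varepsilon N$ simultaneously.
- **Workload $M$:** for a fixed matrix $M$ and a given row $t$, estimate $(Mx)_t$ within $\varepsilon N$.

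The norm $\gamma_2(M)$ is the minimum, over factorizations $M=AB$, of the largest Euclidean row norm of $A$ times the largest Euclidean column norm of $B$. The matrix norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are entrywise.

### Previous results

Turnstile quantile sketches go back to Gilbert et al. [2] and Cormode and Muthukrishnan [3]. The Dyadic CountSketch [4] uses $O(\varepsilon^{-1}L^{3/2}\log^{3/2}(L/\varepsilon))$ words. Zhao et al. [1] made it $\rho$-zero-concentrated differentially private ($\rho$-zCDP) in the same space, with additional error $O(L\log^{3/2}(L/\varepsilon)/\sqrt\rho)$. See [5, 6] for further work on private CountSketch.

The best previous space bounds are due to Bulánek, Kumar, Meka, Nelson and Sarlós [7]:

- $O(\varepsilon^{-1}L^{3/2}\log(1/\delta))$ words for a rank;
- $O(\varepsilon^{-1}L^{3/2}\log(1/(\varepsilon\delta)))$ words for a quantile;
- a lower bound of $\Omega(\varepsilon^{-1}L)$ words.

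They also show that their factorization method cannot beat $L^{3/2}$ by more than a $\log L$ factor (see also [8]). They leave open the $\sqrt L$ gap for general algorithms. For $d$-dimensional boxes, their method with the dyadic factorization gives $O(\varepsilon^{-1}L^{3d/2})$ words.

### New results

**Theorem 1 (quantiles).** Let $U^{-0.9}\le\varepsilon\le\varepsilon_0$ and $1/U\le\delta\le1/3$. The rank, quantile and all-ranks tasks have space complexity
$$\Theta\left(\min\left\{\frac{L^{3/2}\sqrt h}{\varepsilon},\ \frac{Lh}{\varepsilon^2}\right\}\right)\text{ words}.$$
Here $h=\ln\frac1\delta$ for a rank or a quantile, and $h=\ln\frac1\delta+\ln(1+\frac1{\varepsilon^2L})$ for all ranks. The quantile lower bound holds for the median alone.

**Theorem 2 (boxes).** Fix $d$. Let $U=s^d$, $\delta=1/3$ and $s^{-0.9}\le\varepsilon\le\varepsilon_0(d)$. The workload of axis-parallel boxes in $[s]^d$ has space complexity $\Theta_d(\min\{L^{d+1/2}/\varepsilon,\ L/\varepsilon^2\})$ words.

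In the *grouped* version of a workload $M$, every item carries a group label, and a query applies a row of $M$ to one group. Its matrix is block diagonal with blocks $M$.

**Theorem 3 (all counting workloads).** Let $M$ be any nonzero $0/1$ matrix, let $\varepsilon\le\varepsilon_0$ and $\delta=1/3$, and put
$$\kappa=\min_{M=M'+E}\left(\frac{\gamma_2(M')}{\varepsilon}+\frac{\|E\|_\infty^2}{\varepsilon^2}\right).$$
With at least $\varepsilon^{-2}$ groups, the grouped workload needs $\Omega(\kappa)$ words, and $O(\kappa L)$ words suffice. Here $U$ is the size of the grouped universe.

Both ends occur: point queries need $\Theta(\kappa)$ words [3], and thresholds at constant $\varepsilon$ need $\Theta(\kappa L)$ by Theorem 1. The norm $\gamma_2$ is known to determine the optimal error under approximate differential privacy, up to logarithmic factors [9, 10]. Theorem 3 shows that it also governs memory.

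For privacy, neighboring databases differ by replacing one item, as in [1]. We allow $\rho=\infty$, meaning no privacy.

**Theorem 4 (private linear sketch).** Let $M$ be a real matrix with $\gamma_2(M)\le\gamma\le U$. Let $\varepsilon,\rho\ge1/U$ and $1\le h=O(L)$. There is a linear sketch of $O(\gamma\sqrt{Lh}/\varepsilon+L)$ words, with noise added only at initialization, whose final state is $\rho$-zCDP. It answers each query within $\varepsilon N+O(\gamma\sqrt{h/\rho})$ with probability $1-e^{-h}$.

**Theorem 5 (private quantiles in optimal space).** Let $\varepsilon,\delta,\rho\ge1/U$ and $\bar h=\ln(L/(\varepsilon\delta))$. Both of the following are possible in $O(L^{3/2}\sqrt{\bar h}/\varepsilon)$ words.

(a) A $\rho$-zCDP linear sketch estimates all ranks within $\varepsilon N+O(L\sqrt{\bar h/\rho})$ with probability $1-\delta$.

(b) Let $\mathcal M$ be any offline mechanism that is $\rho$-zCDP with $\rho=\Omega(1/L)$, or $(\varepsilon_p,\delta_p)$-DP with $\varepsilon_p=\Omega(1)$ and $\delta_p\ge U^{-O(1)}$. There is a turnstile algorithm whose output has the same privacy guarantee. On each input, its output either is distributed exactly as $\mathcal M(x)$, or gives all ranks within $\varepsilon N$ with probability $1-\delta$.

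For $U^{-0.9}\le\varepsilon\le1/L$, this space equals the non-private optimum of Theorem 1. Allowing an extra additive error $E_0\le U$ does not evade that lower bound when $n\ge U^5$, since one can repeat each update $\lceil E_0/\varepsilon\rceil$ times.

These results concern memory. Our sketch is dense and its decoder solves a convex program, so it is slower than CountSketch.

### Ideas and credit

We first show that small memory forces an algorithm to hide an individual point among random background points. We then show that hiding points forces error, as in a privacy lower bound.

Random shifts are familiar from reductions of streaming to linear sketching [11], and geometric weights from augmented-indexing arguments [12, 13]. Our tree gadget is a relative of the Haar tests in [7]. Section 4 draws on the duality method of Linial and Shraibman [14] and resembles fingerprinting arguments in privacy. The sketch combines random projection, noise and least squares (compare [15]) with a debiasing step of the kind used in high-dimensional regression [16].

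## 2. Small memory hides a point

Information is measured in nats. We write KL for relative entropy and TV for total variation distance.

Fix an algorithm with $S$ bits of memory and random string $\omega$. Let $q=\lfloor U^2/4\rfloor$. Draw $Z$ uniformly from $\{0,\dots,q-1\}^U$, and let $\mathsf s$ be the state after inserting $Z$ in a fixed order.

A *view* is a triple $(\omega,\mathsf s,Y)$ with $Y\in\mathbb Z_q^U$. The base view is $V_0=(\omega,\mathsf s,Z)$. Integer vectors act on views by the commuting bijections
$$(\omega,\mathsf s,Y)+y=(\omega,\mathsf s,Y-y\bmod q).$$
Views have two properties.

**(V1)** *Let $y\ge0$ be fixed, with mass $O(U^{5/4})$. Queries about $y$ can be answered from $V_0+y$ with failure probability at most $\delta+U^{-1/2}$. This remains true after $O(U^{5/4})$ further insertions.*

To see this, resume the algorithm from $\mathsf s$ and delete $Y_u\in\{0,\dots,q-1\}$ copies of each $u$. If $Z\ge y$, this is a run on a legal stream that is independent of $\omega$ and ends at $y$. The condition $Z\ge y$ fails with probability at most $\|y\|_1/q\le U^{-1/2}$.

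**(V2)** *If $X$ is independent of $V_0$ and $y$ is a function of $X$, then $I(X;V_0+y)\le S$.*

Indeed, $(\omega,Z-y\bmod q)$ is independent of $X$, and $\mathsf s$ has entropy at most $S$.

Now choose $w$ disjoint blocks of the universe. For block $i$, let $\pi_i$ be a distribution on the zero vector and the unit vectors of that block. Put
$$K=\lfloor L/4\rfloor,\qquad\eta=\frac{2S}{wK}.$$

**Lemma 6.** There are an integer $1\le a\le U^{1/4}$ and a random *background* $z\ge0$, independent of $V_0$, with the following properties.

1. The vector $z$ is supported on the blocks and has mass at most $2a-1$ in each. The mass in block $i$ is exactly $2a-1$ if $\pi_i$ never gives zero.
2. Put $V=V_0+z$. At least $w/2$ blocks $i$ are *good*: for $X\sim\pi_i$ independent of $V$, we have $I(X;V+aX)\le\eta$.

*Proof.* Draw independent $X_{i,k}\sim\pi_i$ for $0\le k<K$, and set $z_k=\sum_{j\le k}2^j\sum_iX_{i,j}$. By (V2) and the chain rule, some $k$ satisfies
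$$I(X_{\cdot,k};V_0+z_{K-1}\mid X_{\cdot,>k})\le S/K.$$
The higher scales can be subtracted from the view and are independent of what remains. Hence $I(X_{\cdot,k};V_0+z_k)\le S/K$.

Take $a=2^k$ and $z=z_k$. By independence, $\sum_iI(X_{i,k};V)\le S/K$, so at least half of the terms are at most $\eta$. For such an $i$, write $V=V'+aX_{i,k}$. Then $V+aX$ is obtained from $V'+aX$ by adding an independent vector. Data processing gives
$$I(X;V+aX)\le I(X;V'+aX)=I(X_{i,k};V)\le\eta.\qquad\square$$

## 3. The lower bound in Theorem 1

Let $\ell=\lfloor0.05\log_5U\rfloor$. The blocks are consecutive intervals of length $5^\ell$ inside $\{2,\dots,U-1\}$. Identify each block with $\{1,\dots,5\}^\ell$ in lexicographic order. We apply Lemma 6 with $\pi_i$ uniform on the unit vectors of block $i$. The number $w$ is chosen in §3.3.

### 3.1 Gadgets

Fix a good block. For a string $p$ of length less than $\ell$, define two random vectors, each consisting of two independent points:

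- $G_p^+$ has two uniform points with prefix $p3$.
- $G_p^-$ has one uniform point with prefix $p1$ and one with prefix $p5$.

Set $\sigma(2)=-1$, $\sigma(4)=1$, and $\sigma(1)=\sigma(3)=\sigma(5)=0$. Suppose $p=t_{<j}$ and $t_j$ is even. Then $G_p^-$ contributes exactly $1$ to the rank of $t$, and $G_p^+$ contributes exactly $1+\sigma(t_j)$.

Let $\tau(p)=\mathrm{TV}(V+aG_p^+,\,V+aG_p^-)$.

**Lemma 7.** For uniform $t$ in the block, $\frac1\ell\sum_{j=1}^\ell\mathbb E\,\tau(t_{<j})\le7\sqrt{\eta/\ell}$.

*Proof.* Let $\nu_{pc}$ be the law of $V+aX$ for a uniform point $X$ with prefix $pc$. Let $\nu_p$ be the average of these five laws, and put $\iota(p)=\frac15\sum_c\mathrm{KL}(\nu_{pc}\|\nu_p)$. By the chain rule,
$$\sum_j\mathbb E\,\iota(t_{<j})\le\eta.$$
Pinsker's inequality and the triangle inequality give $\mathrm{TV}(\nu_{pc},\nu_{pc'})\le\sqrt{10\,\iota(p)}$. Replacing the two points of a gadget one at a time gives $\tau(p)\le2\sqrt{10\,\iota(p)}$. Jensen's inequality finishes the proof. $\square$

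### 3.2 Biasing many levels costs little information

Let $J$ consist of the $r\le\ell$ levels $j$ with the smallest $\mathbb E\,\tau(t_{<j})$, and let $0\le\lambda\le1$. Given $t$, form the view
$$V+a\sum_{j\in J}G^{\,\beta_j}_{t_{<j}}$$
with independent signs $\beta_j$ and independent gadgets. Call its law $Q_t$ if the signs are unbiased, and $P_t$ if $\mathbb E\beta_j=\lambda\sigma(t_j)$.

All the biases push the rank of $t$ upward. The next lemma shows that their information costs nevertheless only add. The reason is that the direction of each bias is set by a fresh digit of $t$.

**Lemma 8.** $\mathbb E_t\,\mathrm{KL}(P_t\|Q_t)\le7\lambda^2r\sqrt{\eta/\ell}$.

*Proof.* Add the gadgets in increasing order of level. Just before level $j\in J$, the two laws $P$ and $Q$ depend only on $p=t_{<j}$. Fix $p$.

Let $P^\pm$ and $Q^\pm$ be the laws after adding $aG_p^\pm$. Put $\bar P=(P^++P^-)/2$ and $\bar Q=(Q^++Q^-)/2$. If $t_j=c$, the new laws are $\bar Q$ and
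$$P_c=\bar P+\tfrac12\lambda\sigma(c)(P^+-P^-).$$
The digit $c$ is uniform and $\mathbb E\sigma(c)=0$, so $\mathbb E_cP_c=\bar P$. Therefore
$$\mathbb E_c\,\mathrm{KL}(P_c\|\bar Q)=\mathrm{KL}(\bar P\|\bar Q)+\mathbb E_c\,\mathrm{KL}(P_c\|\bar P).$$
The first term is at most $\mathrm{KL}(P\|Q)$ by data processing. For the second, bounding KL by $\chi^2$ gives
$$\mathrm{KL}(P_c\|\bar P)\le\frac{\lambda^2}2\sum_v\frac{(P^+(v)-P^-(v))^2}{P^+(v)+P^-(v)}\le\lambda^2\,\mathrm{TV}(P^+,P^-).$$
Now $P$ is the law of $V$ plus an independent vector, and additions commute. Hence $\mathrm{TV}(P^+,P^-)\le\tau(p)$.

So level $j$ increases the expected divergence by at most $\lambda^2\mathbb E\,\tau(t_{<j})$. Sum over $J$ and apply Lemma 7. $\square$

### 3.3 An accurate algorithm detects the bias

Let $b=\max\{10,c_0h\}$. Since $h\le3L$, we can choose the constant $c_0\le1/8$ so that $10^6b\le\ell$. Set
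$$r=\min\{\ell,\lfloor b/\varepsilon^2\rfloor\},\qquad\Delta=\sqrt{br},\qquad w=\lceil\Delta/\varepsilon\rceil,\qquad\lambda=1000\sqrt{b/r}.$$
For small $\varepsilon_0$ we have $r\ge10^6b$, so $\lambda\le1$. Also $r\le w$ and $w5^\ell\le U-2$.

We will prove $\eta=\Omega(\ell)$. This gives $S=\Omega(wK\ell)$, which is $\Omega(wL)$ words. Since $w=\Theta(\min\{\sqrt{Lh}/\varepsilon,\ h/\varepsilon^2\})$, this is the claimed bound.

**The rank gap.** The vector represented by the view has a fixed mass $N\le4aw$, so $\varepsilon N\le8a\Delta$. The rank of $t$ is
$$R(t)=R_0+aT+R_1.$$
Here $R_0$ is the known mass of the earlier blocks, $T$ counts the gadget points of this block that are at most $t$, and $R_1\in[0,2a]$ comes from the background.

Given $t$, the variable $T$ is a sum of $r$ independent variables in $[0,2]$. By Hoeffding's inequality, it is within $2\Delta$ of its mean except with probability $2e^{-2b}$.

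Let $\mu_t$ be its mean under $Q_t$. Under $P_t$ its mean is
$$\mu_t+\tfrac\lambda2\,|\{j\in J:t_j\text{ is even}\}|.$$
Except with probability $e^{-2r/25}\le e^{-2b}$ over $t$, at least $r/5$ of these digits are even. In that case the shift is at least $100\Delta$.

Put $\theta=\lfloor R_0+a(\mu_t+50\Delta)\rfloor$. Each of the following then holds except with probability $3e^{-2b}$:
$$R(t)\le\theta-45a\Delta\ \text{ under }Q_t,\qquad R(t)\ge\theta+45a\Delta\ \text{ under }P_t.\tag{1}$$

We will use the standard inequality, valid for every event $\mathcal E$,
$$\mathrm{KL}(P\|Q)\ge P(\mathcal E)\ln\frac1{Q(\mathcal E)}-\ln2.\tag{2}$$

**One rank.** By starting from the median of a constant number of copies of the algorithm, we may assume its failure probability is at most $e^{-b}$. Given $t$ and the view, estimate $R(t)$ using (V1) and compare the estimate with $\theta$. By (1), this test distinguishes the two joint laws of $t$ and the view, with error at most $3e^{-b}$ under each. Inequality (2) and Lemma 8 give
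$$b/4\le\mathbb E_t\,\mathrm{KL}(P_t\|Q_t)\le7\cdot10^6\,b\sqrt{\eta/\ell}.\tag{3}$$
Hence $\eta=\Omega(\ell)$.

**The median.** We have $0\le\theta\le2N$. Insert $2N-\theta$ copies of the element $1$ and $N+\theta$ copies of the element $U$. The mass becomes $4N$, and the rank of $t$ becomes $2N+R(t)-\theta$.

Since $4\varepsilon N<45a\Delta$, an approximate median exceeds $t$ in the first case of (1) and is at most $t$ in the second. So (3) follows again.

**All ranks.** If $\ln(1/\delta)\ge h/2$ or $c_0h\le10$, the bound for one rank suffices. Otherwise $b=c_0h$ and $1/(\varepsilon^2L)\ge e^{4b}-1$. It follows that $r=\ell$ and that $m=\lceil e^b\rceil$ is at most $w/(2r)$.

Choose $m$ good blocks. In each, draw an independent uniform query and plant gadgets as above. The total mass is still at most $4aw$. Let $Q$ be the joint law of the queries and the view when all signs are unbiased. Let $P^{(i)}$ be the law when only block $i$ is biased.

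Adding the gadgets of the other blocks is post-processing. So Lemma 8 also bounds $\mathrm{KL}(P^{(i)}\|Q)$.

Estimate all ranks using (V1). Let $\mathcal E_i$ be the event that query $i$ is the only one whose estimate exceeds its threshold. By (1),
$$P^{(i)}(\mathcal E_i)\ge\tfrac23-U^{-1/2}-3me^{-2b}\ge\tfrac12.$$
The events $\mathcal E_i$ are disjoint, so $Q(\mathcal E_i)\le e^{-b}$ for some $i$. By (2), $\mathrm{KL}(P^{(i)}\|Q)\ge b/4$, and again $\eta=\Omega(\ell)$. $\square$

## 4. The lower bounds in Theorems 2 and 3

### 4.1 A correlation inequality

For a matrix $H$, let $\|H\|_{\infty\to1}=\max_{\|f\|_\infty\le1}\|Hf\|_1$. For an integer $r\ge1$, define the norm
$$\|H\|_{(r)}=r^{-1/2}\|H\|_1+\|H\|_{\infty\to1}.$$

Fix a random view $V$ and a weight $a$. Consider finitely many linear queries $t$ and labels $u$. Each label has two random integer vectors $G_u^\pm$, called gadgets. Put $\tau_u=\mathrm{TV}(V+aG_u^+,V+aG_u^-)$.

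**Lemma 9.** Let $\|H\|_1=1$ and $\Delta\ge1$. Make two assumptions.

- Whenever $H(t,u)\ne0$, the values $\langle t,G_u^\pm\rangle$ are deterministic, and their difference $D(t,u)=\langle t,G_u^+\rangle-\langle t,G_u^-\rangle$ lies in $\{-1,0,1\}$.
- There are functions $\varphi_t$ with $\Pr[|\varphi_t(V+ay)-\langle t,y\rangle|>\Delta]\le\delta'$ for every fixed sum $y$ of $r$ gadget outcomes.

Then there are weights $W(t,u)\in[1-\tau_u-\delta',\,1]$ such that
$$\sum_{t,u}H(t,u)D(t,u)W(t,u)\le4\Delta\|H\|_{(r)}.\tag{4}$$
If moreover $G_u^-=0$ for all $u$ and $D\ge0$, we can take $W(t,u)=\mathbb E[f_t(V)g_u(V)]$. Here $f_t$ and $g_u$ take values in $[0,1]$, with $\mathbb Ef_t\ge1-\delta'$ and $\mathbb Eg_u=1-\tau_u$.

*Proof.* Regard $\mu=|H|$ as a probability distribution. Let $\nu_u^\pm$ be the law of $V+aG_u^\pm$. Put $m_u=\min(\nu_u^+,\nu_u^-)$, which has total mass $1-\tau_u$.

Draw $t$ from its $\mu$-marginal. Independently for $k=1,\dots,r$, draw $u_k\sim\mu(\cdot\mid t)$, a uniform sign $\beta_k$, and a gadget $G_k\sim G_{u_k}^{\beta_k}$. Define
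$$c_k=\frac{m_{u_k}(V+aG_k)}{\nu_{u_k}^{\beta_k}(V+aG_k)}\in[0,1],\qquad T=\frac1r\sum_k\operatorname{sign}H(t,u_k)\,\beta_kc_k.$$
Given $(t,V)$, the summands are independent and bounded by $1$ in absolute value. Their common mean is
$$\sum_u\mu(u\mid t)\operatorname{sign}H(t,u)\,F_V(u),$$
where $F_V(u)=\mathbb E[\beta_1c_1\mid V,u_1=u]\in[-1,1]$ does not depend on $t$. Hence $\mathbb E|T|\le r^{-1/2}+\|H\|_{\infty\to1}$.

Let $\operatorname{cl}$ denote clipping to $[-2\Delta,2\Delta]$, and put $e=\langle t,\sum_kG_k\rangle-\varphi_t(V+a\sum_kG_k)$. Then
$$\mathbb E[\operatorname{cl}(e)\,T]\le2\Delta\|H\|_{(r)}.\tag{5}$$
By symmetry, the left side equals $\mathbb E[\operatorname{cl}(e)\operatorname{sign}H(t,u_1)\beta_1c_1]$.

Condition on $t$, on $u_1=u$, and on $Y=\sum_{k\ge2}G_k$. For either sign $\beta_1$, the factor $c_1$ turns the law of $V+aG_1$ into $m_u$. Write
$$e_v=\langle t,Y+G_u^-\rangle-\varphi_t(v+aY).$$
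The conditional expectation is then
$$\tfrac12\operatorname{sign}H(t,u)\sum_vm_u(v)\big[\operatorname{cl}(e_v+D(t,u))-\operatorname{cl}(e_v)\big].$$
The bracket equals $D(t,u)\psi_v$, where $\psi_v=\operatorname{cl}(e_v+1)-\operatorname{cl}(e_v)$ if $D(t,u)\ge0$, and $\psi_v=\operatorname{cl}(e_v)-\operatorname{cl}(e_v-1)$ otherwise. We have $\psi_v\in[0,1]$, and $\psi_v=1$ whenever $|e_v|\le\Delta$.

Set $W(t,u)=\mathbb E_Y\sum_vm_u(v)\psi_v$ on the support of $H$. Then (5) becomes (4). Since $m_u\le\nu_u^-$, the accuracy assumption gives $W(t,u)\ge1-\tau_u-\delta'$.

In the special case, $\nu_u^-$ is the law $\nu$ of $V$, and $\psi_v$ does not depend on $u$. Take $f_t(v)=\mathbb E_Y\psi_v$ and $g_u=m_u/\nu$, with $f_t=1$ on zero rows of $H$. $\square$

In both applications, we take $V$ and $a$ from Lemma 6 and set $r=w$. The gadgets have mass at most $2$, and the gadgets and queries lie in one good block. The function $\varphi_t$ is the answer from (V1), divided by $a$. The total mass is at most $4aw$, and the background adds at most $2a$ to a query. We may therefore take
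$$\Delta=4\varepsilon w+2.\tag{6}$$
By a constant number of repetitions at the outset, $\delta'$ can be any small constant.

### 4.2 Boxes

Let $C$ be the $(d-1)$-fold tensor power of the $s\times s$ matrix with entries $1/(i-j+\frac12)$. For $d=1$, take $C=(1)$. We use three facts.

- Hilbert's inequality bounds the operator norm of $C$ by $\pi^{d-1}$.
- $\|C\|_1=\Theta_d((sL)^{d-1})$.
- The entries $C(t',x')$ with $x'\le t'$ coordinatewise are positive, and they carry at least a $2^{1-d}$ fraction of $\|C\|_1$.

Let $\ell=\lfloor0.05\log_5s\rfloor$ and $w=\lfloor c\min\{\varepsilon^{-2},L^{d-1/2}/\varepsilon\}\rfloor$, for a small constant $c=c(d)$. Take $w$ disjoint blocks $\{1,\dots,5\}^\ell\times[s]^{d-1}$ along the first axis. Under $\pi_i$, the first coordinate is uniform. The remaining coordinates are independent of it and follow the column marginal of $|C|/\|C\|_1$.

Fix a good block. A label is a pair $(p,x')$, and its gadgets are $G_p^\pm$ from §3.1 with remaining coordinates $x'$. A query $(t,t')$ is the box of all points in the block that are coordinatewise at most $(t,t')$. With $j=|p|+1$, define
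$$H((t,t'),(p,x'))=\frac{\sigma(t_j)\,\mathbf 1[p=t_{<j}]\,C(t',x')}{5^\ell\,(2\ell/5)\,\|C\|_1}.$$
Then $\|H\|_1=1$. On the support of $H$ we have $D=\sigma(t_j)\mathbf 1[x'\le t']$, so $HD=|H|\,\mathbf 1[x'\le t']$.

Under $|H|$, the level $j$ is uniform, $p$ is uniform given $j$, and $x'$ has the same law as under $\pi_i$. Applying the proof of Lemma 7 conditionally on $x'$ and averaging gives $\mathbb E\tau_u\le7\sqrt{\eta/\ell}$. So the left side of (4) is at least
$$2^{1-d}-\delta'-7\sqrt{\eta/\ell}.$$

Next we bound $\|H\|_{\infty\to1}$. Let $|f(p,x')|\le1$, and write $f_p=f(p,\cdot)$. For uniform $t$, the vectors $\sigma(t_j)Cf_{t_{<j}}$ are martingale differences, and hence are orthogonal in expectation. Thus
$$\mathbb E_t\Big\|\sum_j\sigma(t_j)Cf_{t_{<j}}\Big\|_1\le s^{(d-1)/2}\Big(\sum_j\mathbb E\|Cf_{t_{<j}}\|_2^2\Big)^{1/2}\le(\pi s)^{d-1}\sqrt\ell.$$
Dividing by $(2\ell/5)\|C\|_1$ gives $\|H\|_{\infty\to1}=O_d(L^{1/2-d})$.

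By (6), the right side of (4) is at most
$$(16\varepsilon w+8)\big(w^{-1/2}+O_d(L^{1/2-d})\big).$$
This is below $2^{-d}$ when $c$ and then $\varepsilon_0$ are small and $U$ is large. Taking $\delta'\le2^{-d-1}$ forces $\eta=\Omega_d(\ell)$. The space is therefore $\Omega_d(wL)$ words. $\square$

### 4.3 Arbitrary counting workloads

Let $w=\lfloor\kappa/2500\rfloor$. Since $\kappa\le\varepsilon^{-2}$, we can use $w$ groups as blocks. Suppose first that $w\ge1/\varepsilon$.

**A dual witness.** Choose $H$ with $\|H\|_1=1$ that maximizes $\Lambda=\langle H,M\rangle/\|H\|_{(w)}$. The dual unit ball of a sum of two norms is the Minkowski sum of their dual unit balls. Hence $M=M'+E$, where $\|E\|_\infty\le\Lambda/\sqrt w$ and $M'/\Lambda$ is a convex combination of rank-one sign matrices. In particular $\gamma_2(M')\le\Lambda$, so
$$\kappa\le\frac\Lambda\varepsilon+\frac{\Lambda^2}{w\varepsilon^2}.\tag{7}$$

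Grothendieck's factorization theorem [17] gives probability distributions $p_1$ on the rows and $p_2$ on the columns such that, for all $f$ and $g$,
$$|f^{\mathsf T}Hg|\le2\|H\|_{\infty\to1}\|f\|_{L^2(p_1)}\|g\|_{L^2(p_2)}.$$
For $[0,1]$-valued $f$ and $g$, let $H[f,g]$ have entries $f_tH(t,u)g_u$. Then
$$\|H[f,g]\|_{(w)}\le w^{-1/2}\,\mathbb E_{|H|}[f_tg_u]+2\|H\|_{\infty\to1}\sqrt{\mathbb E_{p_1}f\cdot\mathbb E_{p_2}g}.\tag{8}$$

**The hard distribution.** Let $p_3$ be the column marginal of $|H|$. In every block, let $\pi_i$ be the equal mixture of the zero vector, $p_2$ and $p_3$. In a good block, use the gadgets $G_u^-=0$ and $G_u^+=e_u$, the $u$th unit vector. Then $D=M$.

For $X\sim\pi_i$, Pinsker's inequality bounds by $\sqrt\eta$ the average distance between the conditional and unconditional laws of $V+aX$. The triangle inequality then gives $\mathbb E_{p_2}\tau_u\le3\sqrt\eta$ and $\mathbb E_{p_3}\tau_u\le3\sqrt\eta$.

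Take $\delta'\le1/64$, and suppose for contradiction that $3\sqrt\eta\le1/64$. Use the product form of $W$ from Lemma 9, together with $1-fg=(1-f)+f(1-g)$. By the maximality of $\Lambda$,
$$\sum_{t,u}HM(1-W)\le\Lambda\,\mathbb E_V\Big(\|H[1-f,1]\|_{(w)}+\|H[f,1-g]\|_{(w)}\Big).$$
By (8) and Jensen's inequality, each of the two expectations is at most $\frac14\|H\|_{(w)}$. Hence $\sum HMW\ge\frac12\Lambda\|H\|_{(w)}$.

Now (4) and (6) give $\Lambda\le8\Delta\le48\varepsilon w$. By (7), $\kappa\le2352w<\kappa$, a contradiction. So $\eta=\Omega(1)$, and the space is $\Omega(w)=\Omega(\kappa)$ words.

**The case $w<1/\varepsilon$.** Here $\kappa=O(1/\varepsilon)$, and a standard reduction suffices. Fix an entry $M(t,u)=1$. Alice holds bits $y_{i,k}$ for $1\le i\le1/(10\varepsilon)$ and $0\le k<K$. She inserts $4^ky_{i,k}$ copies of $u$ into group $i$.

Bob knows the scales above $k$. He deletes them and asks query $t$ in group $i$. The lower scales contribute less than $4^k/3$, and the error is at most $\frac2{15}4^k$, so he learns $y_{i,k}$. The linear lower bound for augmented indexing [12] gives $S=\Omega(K/\varepsilon)$. $\square$

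## 5. The sketch: proof of Theorem 4

We prove a slightly stronger statement. Write $E_*=\varepsilon N+O(\gamma\sqrt{h/\rho})$. There is an event $\mathcal G$ of probability at least $1-e^{-h}/2$ such that, for each query and each $k\ge1$,
$$\Pr[\mathcal G\text{ holds and the error exceeds }kE_*]\le e^{-kh}/2.\tag{9}$$

**Construction.** Write $M=AB$, where the rows of $A$ have norm at most $\gamma$ and the columns of $B$ have norm at most $1$. Let $m=\lceil C(\gamma\sqrt{Lh}/\varepsilon+L)\rceil$ for a large constant $C$.

Let $\Phi$ and $\Psi$ be independent matrices with $m$ rows and independent $\mathcal N(0,1/m)$ entries. Maintain $N$ and
$$y=\Phi Bx+\xi,\qquad y'=\Psi Bx+\xi'.$$
The initial values $\xi,\xi'$ have independent $\mathcal N(0,\zeta^2)$ entries, where $\zeta=4/\sqrt\rho$. Any column of $\Phi B$ or $\Psi B$ with norm greater than $2$ is replaced by zero.

To decode, let $\hat x$ minimize $\|\Phi B\hat x-y\|_2$ over nonnegative real vectors of mass $N$. For a row $\alpha$ of $A$, output
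$$\langle\alpha,B\hat x\rangle+\langle\Psi\alpha,\ y'-\Psi B\hat x\rangle.$$

**Privacy.** For any fixed matrices, replacing one item leaves $N$ unchanged and moves $(y,y')$ by at most $4\sqrt2$ in Euclidean norm. The Gaussian mechanism [18] gives zCDP with parameter $32/(2\zeta^2)=\rho$.

**The first stage.** We use the matrix deviation inequality [19]. For a bounded set $\mathcal T$ with Gaussian width $w(\mathcal T)$ and radius $\operatorname{rad}(\mathcal T)$, it states that, with probability at least $1-2e^{-z}$,
$$\sup_{v\in\mathcal T}\big|\|\Phi v\|_2-\|v\|_2\big|=O\left(\frac{w(\mathcal T)+\sqrt z\operatorname{rad}(\mathcal T)}{\sqrt m}\right).$$
Take $\mathcal T=\mathcal K-\mathcal K$, where $\mathcal K$ is the convex hull of the columns of $B$. This set has width $O(\sqrt L)$ and radius at most $2$.

Let $\mathcal G$ be the event that the supremum is $O(\sqrt{L/m})$, that no column was replaced, and that $\|\xi\|_2,\|\xi'\|_2\le2\zeta\sqrt m$. Since $h=O(L)$ and $m\ge CL$, the deviation inequality and Gaussian norm concentration give $\Pr[\mathcal G]\ge1-e^{-h}/2$.

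Put $v=B(x-\hat x)$. The minimality of $\hat x$ gives $\|\Phi v\|_2\le2\|\xi\|_2$. So on $\mathcal G$,
$$\|v\|_2=O\big(N\sqrt{L/m}+\zeta\sqrt m\big).\tag{10}$$

**The second stage.** When no column is replaced, the error is
$$\big(\langle\Psi\alpha,\Psi v\rangle-\langle\alpha,v\rangle\big)+\langle\Psi\alpha,\xi'\rangle.$$
Fix $\Phi,\xi,\xi'$ satisfying their conditions in $\mathcal G$. This fixes $v$ and leaves $\Psi$ independent.

The first term is an average of $m$ independent centered variables with subexponential norm $O(\gamma\|v\|_2)$. The second is Gaussian with variance at most $4\gamma^2\zeta^2$. Since $h\le m$, Bernstein's inequality and (10) bound the error by
$$O\big(k\gamma\|v\|_2\sqrt{h/m}+k\gamma\zeta\sqrt h\big)=k\cdot O\big(\gamma N\sqrt{Lh}/m+\gamma\zeta\sqrt h\big),$$
except with probability $4e^{-4kh}$. For large $C$, this proves (9).

**Precision.** For a large constant $C'$, round the entries of $\Phi B$ and $\Psi B$ toward zero to multiples of $U^{-C'}$. Round the initial noise to the same grid, and keep the counters modulo $U^{C'}$. Each counter then takes $O(1)$ words.

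Sensitivity does not increase. The noiseless counters lie on the grid, so rounding the noise and reducing modulo $U^{C'}$ are post-processing. On $\mathcal G$ there is no overflow. The rounding perturbs $y$ and $y'$ by an arbitrarily small inverse polynomial in $U$, which the bounds above absorb. $\square$

## 6. The remaining upper bounds

Every box in $[s]^d$ is a disjoint union of $O_d(L^d)$ dyadic boxes, and every point lies in $O_d(L^d)$ dyadic boxes. So boxes have $\gamma_2=O_d(L^d)$, and thresholds have $\gamma_2=O(L)$.

We also use the perfect $\ell_1$ sampler of Jayaram and Woodruff [20]. With free randomness it takes $O(L^2)$ bits and fails with probability at most $1/2$. Otherwise it returns a sample from $x/N$, up to variation distance $U^{-c}$ for any desired constant $c$. Thus, for $Ch\le k\le U^{O(1)}$, we can obtain $k$ independent samples in $O(kL)$ words, at a cost of $\delta/10$ in failure probability.

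Below, $F=R/N$, and $C$ is a large constant. It suffices to achieve error $O(\varepsilon)$ and then rescale $\varepsilon$.

### Theorems 2 and 3

For boxes, use either Theorem 4 or $O(\varepsilon^{-2})$ samples, whichever is smaller.

For Theorem 3, take an optimal decomposition $M=M'+E$. Grouping changes neither $\gamma_2(M')$ nor $\|E\|_\infty$. Answer $M'$ by Theorem 4. Answer $E$ by an empirical mean of $O(1+\|E\|_\infty^2/\varepsilon^2)$ samples. Either $\|E\|_\infty\ge1/2$ or $\gamma_2(M')\ge1/2$, so $\kappa\ge1$. The total is therefore $O(\kappa L)$ words. $\square$

### Theorem 1

By the Dvoretzky–Kiefer–Wolfowitz (DKW) inequality, $O(h/\varepsilon^2)$ samples solve all three tasks. This gives the second term of the minimum. Theorem 4 gives the first term for one rank. It remains to obtain the first term for the other two tasks.

**One quantile.** Draw $k=\lceil Ch/\varepsilon\rceil$ samples. These fit in the budget because $h=O(L)$. Independently, keep the rank sketch of Theorem 4 with parameter $Ch$, giving estimates $\hat F$. Output the smallest sampled $y$ with $\hat F(y)\ge\phi-2\varepsilon$.

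Represent the samples as $F^{-1}$ of uniform variables. With probability at least $1-e^{-\varepsilon k}$, one of these variables is within $\varepsilon$ of $\phi$. The first such sample $y_0$ has $F(y_0)\ge\phi-\varepsilon$ and $F(y_0-1)\le\phi+\varepsilon$. It passes the test with probability at least $1-e^{-Ch}$. In that case the output satisfies $F(y-1)\le\phi+\varepsilon$.

For $j\ge1$, consider the elements $y$ with
$$\phi-(j+3)\varepsilon\le F(y)<\phi-(j+2)\varepsilon.$$
Apart from the smallest, they have total probability at most $\varepsilon$. So at most $1+\varepsilon k$ distinct ones are sampled in expectation. Each passes the test only if its error exceeds $j\varepsilon$. By (9), the probability that any of them passes, for any $j$, is at most
$$e^{-Ch}+(1+\varepsilon k)\sum_{j\ge1}e^{-jCh}\le\delta/4.$$
Otherwise the output also satisfies $F(y)\ge\phi-3\varepsilon$.

**All ranks.** We may assume $\varepsilon^2L\le h$, since otherwise the sampling bound is the smaller one. Put $\mu=\varepsilon\sqrt{L/h}\le1$. The definition of $h$ gives $\ln(1/\mu)\le h$.

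Draw $\lceil Ch/\mu\rceil=O(\sqrt{Lh}/\varepsilon)$ samples, and use them and $0$ as *anchors*. With probability at least $1-\delta/4$, every maximal interval without an anchor has probability mass at most $\mu$. This follows from a union bound over the at most $2/\mu$ grid intervals of length $\mu/2$ in $[0,1]$.

There are $e^{O(h)}$ anchors. So an independent rank sketch with parameter $O(h)$ estimates $F$ within $\varepsilon$ at all of them, with probability at least $1-\delta/4$.

Draw $k=\lceil C\sqrt{Lh}/\varepsilon\rceil$ further samples. Use them to estimate the mass between each query and the preceding anchor. In each gap, apply Bernstein's inequality to the number of samples, and then DKW conditionally on that number. After a union bound over the gaps, all these estimates have error
$$O\big(\sqrt{\mu h/k}+h/k\big)=O(\varepsilon)$$
with probability at least $1-\delta/4$. The total space is $O(L^{3/2}\sqrt h/\varepsilon)$ words. $\square$

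### Theorem 5

**(a)** Keep two independent sketches from Theorem 4, each with privacy budget $\rho/2$. By composition [18], the pair is $\rho$-zCDP.

The first sketch is for the workload of dyadic intervals, which has $\gamma_2=O(\sqrt L)$. With parameter $CL$ it uses $O(L^{3/2}/\varepsilon)$ words. With probability at least $1-\delta/2$, it estimates all dyadic intervals within a known bound $E_1=\varepsilon N+O(L/\sqrt\rho)$.

Starting from the root, split every non-singleton interval whose estimate exceeds $2E_1$. A split interval has true mass greater than $\varepsilon N$, so the resulting partition has $O(L/\varepsilon)$ parts. Each part is a singleton or has mass at most $3E_1$.

The second sketch is for thresholds, with parameter $C\bar h$. It is independent of the partition. So with probability at least $1-\delta/2$, it estimates the ranks of all right endpoints within $\varepsilon N+O(L\sqrt{\bar h/\rho})$. Answer a query $t$ using the largest right endpoint that is at most $t$, or by $0$ if there is none. This adds at most $3E_1$ to the error.

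**(b)** Run the sketch from (a) with accuracy $\varepsilon/2$ and a budget $\rho=\Theta(1/L)$ small enough to imply the required privacy guarantee. For approximate DP this is possible because $\rho$-zCDP implies $(\rho+2\sqrt{\rho\ln(1/\delta_p)},\delta_p)$-DP [18].

Let $m=\lceil CL^{3/2}\sqrt{\bar h}/\varepsilon\rceil$. Also maintain the $2m$ power sums $\sum_ux_uu^j$, for $0\le j<2m$, modulo a prime in $(n,2n]$.

- If $N\le m$, then $x$ is $m$-sparse. The power sums determine it, by the invertibility of Vandermonde matrices. Recover $x$ and output $\mathcal M(x)$.
- If $N>m$, output the estimates from (a). Their privacy error is $O(L^{3/2}\sqrt{\bar h})$, which is at most $\varepsilon N/2$ for large $C$.

Neighboring databases have the same $N$, so they take the same branch. Each branch has the required privacy guarantee. $\square$
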